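\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{Theoremintro}{Theorem}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{Definition}[Theorem]{\bf Definition}

\def\acts{\curvearrowright}
\def\phi{\varphi}
\newcommand{\T}{\mathcal T}
\newcommand{\E}{\mathcal E}
\newcommand{\I}{\mathcal I}
\newcommand{\kk}{\Bbbk}
\newcommand{\sub}{\subseteq}
\newcommand{\rt}{\varnothing}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Groups with prescribed Tarski numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every integer $k\ge4$ is the Tarski number of a finitely generated residually finite group. For even $k\ge 6$ we also construct a torsion group with Tarski number $k$ whose finite index subgroups have unbounded Tarski numbers. No group or group action with Tarski number below $6$ has the latter property.
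\end{abstract}

\maketitle

\section{Introduction}

All actions and modules in this paper are on the right.

\begin{Definition}
Finite subsets $S_1,S_2$ of a group $G$ are the \emph{translating sets of a paradoxical decomposition} of an action $G\acts X$ if there are pairwise disjoint sets $P_{i,s}\sub X$ ($i=1,2$, $s\in S_i$) with
$$X=\bigcup_{s\in S_1}P_{1,s}\,s=\bigcup_{s\in S_2}P_{2,s}\,s .$$
The least value of $|S_1|+|S_2|$ is the \emph{Tarski number} $\T(G\acts X)$. For the regular action we write $\T(G)$.
\end{Definition}

Tarski numbers are at least $4$, and by the theorem of J\'onsson and Dekker $\T(G)=4$ exactly when $G$ has a non-abelian free subgroup. Ceccherini-Silberstein, Grigorchuk and de la Harpe \cite{CGH} asked which integers are Tarski numbers of groups. Ershov, Golan and Sapir \cite{EGS} showed that $5$ and $6$ occur (see also \cite{G5}), and that some value between $k$ and $2k$ occurs for each large $k$. As far as we know, no particular integer $k\ge7$ has been shown to occur. Golan \cite[Theorem 1]{G} solved the corresponding problem for actions: each $k\ge4$ is the Tarski number of a faithful transitive action of the free group of rank $k-1$. We solve the problem for groups.

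\begin{Theoremintro}\label{thm:1}
For every $k\ge4$ there is a residually finite group $G$, generated by $k-2$ elements, with $\T(G)=k$. Moreover, whenever $k=m_1+m_2$ with $m_1,m_2\ge2$, the group $G$ has a paradoxical decomposition with translating sets of sizes $m_1$ and $m_2$.
\end{Theoremintro}

Theorem \ref{thm:1} implies Golan's theorem, with rank $k-2$ in place of $k-1$ (Corollary \ref{cor:free}). Its second assertion provides groups with optimal decompositions of different shapes; the lack of such examples is pointed out in \cite[Section 4]{G}.

By \cite{EGS}, some non-amenable group has finite index subgroups with unbounded Tarski numbers. The upper bound given there for the Tarski number of this group is about $10^{10^8}$. For actions, \cite[Theorem 2]{G} gives an example with Tarski number $6$ and leaves open whether $5$ is possible. The next two theorems show that $6$ is the least possible value, for groups as well as for actions.

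\begin{Theoremintro}\label{thm:2}
Let $p$ be a prime and let $k\ge6$ be even. There is a finitely generated residually finite $p$-group $G$ with $\T(G)=k$ whose finite index subgroups have arbitrarily large Tarski numbers.
\end{Theoremintro}

\begin{Theoremintro}\label{thm:3}
If $\T(G\acts X)\le5$, then $\T(H\acts X)\le18$ for every subgroup $H$ of finite index in $G$.
\end{Theoremintro}

Our groups act by triangular operators on modules over a quiver. The lower bounds come from making many subgroups finite, as in Golod's groups \cite{Go}. The use of small subgroups for this purpose is due to Ozawa and to \cite{EGS}, and as in \cite{G} we enumerate all tuples that could give too short a decomposition. The upper bounds come from a linear version of Hall's marriage condition, which we deduce from a stability property of the modules, modelled on King's \cite{K}. To reconcile the two requirements we impose relations only along nested blocks of levels, a device used for nil algebras by Lenagan and Smoktunowicz \cite{LS}.

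We do not know whether the groups of Theorem \ref{thm:1} can be chosen $2$-generated or finitely presented, or whether Theorem \ref{thm:2} holds for odd $k\ge7$.

\vskip .12cm
{\bf Organization.} Section \ref{sec:hall} relates paradoxical decompositions to expansion in modules. Section \ref{sec:quiver} gives a general construction of modules. Theorem \ref{thm:1} is proved in Section \ref{sec:main}, and Theorems \ref{thm:2} and \ref{thm:3} in Section \ref{sec:unbounded}.

\section{Tarski numbers and expanding modules}\label{sec:hall}

Call a pair $(S_1,S_2)$ of finite subsets of $G$ a \emph{Hall pair} for $G\acts X$ if
$$|A_1S_1\cup A_2S_2|\ge|A_1|+|A_2|\qquad\text{for all finite }A_1,A_2\sub X .$$
We use the following known facts; see \cite[Section 2]{EGS} and \cite[Theorem 2.9, Remark 2.8, Lemma 2.3]{G}.

\begin{Theorem}\label{hall}
The sets $S_1^{-1},S_2^{-1}$ are translating sets of a paradoxical decomposition if and only if $(S_1,S_2)$ is a Hall pair. Thus $\T(G\acts X)$ is the least value of $|S_1|+|S_2|$ over Hall pairs, and we may require $1\in S_1\cap S_2$. If $X'\to X$ is an equivariant surjection, then every Hall pair for $X$ is a Hall pair for $X'$.
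\end{Theorem}

Let $c>0$. A linear representation $M$ of $G$ is \emph{$c$-expanding} for $(S_1,S_2)$ if all finite-dimensional subspaces $U_1,U_2\sub M$ satisfy
\begin{equation}\label{eq:exp}
\dim(U_1S_1+U_2S_2)\ge c\,(\dim U_1+\dim U_2).
\end{equation}
Here $US=\sum_{s\in S}Us$. The next lemma is a quantitative form of the fact that nonzero modules over amenable groups are amenable \cite[Theorem 3.2]{B2}. The idea of converting dimensions into functions on the group by averaging comes from Bartholdi \cite{B1}.

\begin{Lemma}\label{transfer}
If $G$ has a nonzero representation which is $c$-expanding for $(S_1,S_2)$, then $|A_1S_1\cup A_2S_2|\ge c(|A_1|+|A_2|)$ for all finite $A_1,A_2\sub G$.
\end{Lemma}

\begin{proof}
Fix a vector $u\ne0$. Given a finite set $A\sub G$, order it uniformly at random. For $g\in A$ let $f_A(g)$ be the probability that $ug$ is not in the span of the vectors $uh$ with $h$ preceding $g$. Then $f_A(g)\ge1/|A|$, and $\sum_g f_A(g)$ is the dimension of the span of $uA$. Also $f_{A'}(gs)\le f_A(g)$ whenever $As\sub A'$.

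Let $(A_1,A_2)$ be a counterexample with $|A_1|+|A_2|$ minimal, and let $A=A_1S_1\cup A_2S_2$. For $t\ge0$ put $A_i(t)=\{g\in A_i:f_{A_i}(g)\le t\}$. Since $f_A\le t$ on $A_i(t)S_i$, minimality gives
$$|\{g\in A: f_A(g)>t\}|\le|A|-|A_1(t)S_1\cup A_2(t)S_2|\le c\sum_{i=1}^2|A_i\setminus A_i(t)| .$$
The last inequality is strict for small $t$. Integrating over $t$, we see that the spans of $uA_1$ and $uA_2$ violate \eqref{eq:exp}.
\end{proof}

A \emph{minimal pair} is a pair $(U_1,U_2)$ violating \eqref{eq:exp} with $\dim U_1+\dim U_2$ as small as possible.

\begin{Lemma}\label{minimal}
Let $(U_1,U_2)$ be a minimal pair and $Z=U_1S_1+U_2S_2$. If $\phi_1,\phi_2,\psi$ are linear maps defined on $M$ with $(\ker\phi_i)S_i\sub\ker\psi$, then
$$\dim\psi(Z)\le c\,\bigl(\dim\phi_1(U_1)+\dim\phi_2(U_2)\bigr).$$
The inequality is strict unless its right side is zero.
\end{Lemma}

\begin{proof}
Let $K_i=U_i\cap\ker\phi_i$, so that $K_1S_1+K_2S_2\sub Z\cap\ker\psi$. If $K_i=U_i$ for both $i$, then $\psi(Z)=0$. Otherwise $(K_1,K_2)$ satisfies \eqref{eq:exp}, and we subtract this inequality from $\dim Z<c(\dim U_1+\dim U_2)$.
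\end{proof}

\section{Quivers and semistable modules}\label{sec:quiver}

From now on $\kk$ is the algebraic closure of $\mathbb F_p$. Fix integers $q\ge1$ and $B\ge2$. A \emph{vertex} is a finite word $v$ in the alphabet $\{1,\dots,q\}$, and its length $|v|$ is its \emph{level}. The empty word $\rt$ is the \emph{root}. We write $v\le w$ if $v$ is a prefix of $w$. A \emph{gate} is a vertex whose level is divisible by $B$.

A \emph{quiver of period $B$} is a directed graph on these vertices, with finitely many arrows between any two of them, such that:
\begin{itemize}
\item if there is an arrow from $v$ to $w$, then $v<w$ and no gate lies strictly between $v$ and $w$;
\item for each gate $r$, the arrows from $rv$ to $rw$ are identified with the arrows from $v$ to $w$.
\end{itemize}
Let $\Gamma(v,w)$ be the $\kk$-span of the paths from $v$ to $w$, and let $e_v$ be the trivial path at $v$. If $r$ is a gate and $v\le r\le w$, then
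\begin{equation}\label{eq:gate}
\Gamma(v,w)=\Gamma(v,r)\otimes\Gamma(r,w).
\end{equation}

A \emph{module} $M$ consists of finite-dimensional spaces $M_v$ and of a linear map $M_v\to M_w$ for each arrow from $v$ to $w$. A \emph{block} of length $N$ is a module which vanishes at levels greater than $N$. For a gate $r$, the spaces $M_{rv}$ with $|v|\le N$ form a block $M[r,N]$. The \emph{free block} $\mathcal P_N$ consists of the spaces $\Gamma(\rt,v)$ with $|v|\le N$.

A \emph{weight} of length $N$ is a function on blocks of the form
$$\theta(L)=\sum_{t=0}^N\theta_t\dim_tL,\qquad\text{where }\theta_t\in\mathbb R\text{ and }\dim_tL=q^{-t}\sum_{|v|=t}\dim L_v .$$
We call $L$ \emph{$\theta$-semistable} if $\theta(K)\ge0$ for every submodule $K\sub L$. We do not require $\theta(L)=0$. Weights are additive in exact sequences, which has two consequences.
\begin{enumerate}
\item[(S1)] Every block $L$ has a $\theta$-semistable quotient $Q$ with $\theta(Q)\ge\theta(L)$. Indeed, take a quotient maximizing $\theta$.
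\item[(S2)] If $Q$ is $\theta$-semistable, so is $Q^{\oplus m}$. Hence every quotient $L$ of $Q^{\oplus m}$ has $\theta(L)\le m\,\theta(Q)$.
\end{enumerate}
Fix $\rho\ge1$. A weight $\theta$ of length $B$ is \emph{admissible} if $\theta(\mathcal P_B)\ge2\rho^B\theta_B>0$.

\begin{Proposition}\label{prune}
Let $C_1,C_2,\dots$ be positive numbers. Put $N_0=B$ and $N_j=l_jN_{j-1}$, where $l_j\ge2$ are integers with $2^{l_j-1}\ge C_j$. Suppose we are given a quiver of period $B$, an admissible weight $\theta$, and subspaces $W_{j,v}\sub\Gamma(\rt,v)$, for $j\ge1$ and $|v|=N_j$, with $\dim W_{j,v}\le C_j\rho^{N_j}$. Then there is a nonzero module $M$ such that
\begin{enumerate}
\item $M[r,B]$ is $\theta$-semistable for every gate $r$;
\item $M_rW_{j,v}=0$ whenever $N_j$ divides $|r|$.
\end{enumerate}
\end{Proposition}

\begin{proof}
We construct weights $\theta^j$ of length $N_j$ and $\theta^j$-semistable quotients $Q^j$ of $\mathcal P_{N_j}$ such that
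\begin{equation}\label{eq:ind}
\theta^j(Q^j)\ge2\rho^{N_j}\theta^j_{N_j}>0 .
\end{equation}
Let $\theta^0=\theta$ and obtain $Q^0$ from $\mathcal P_B$ by (S1).

Let $j\ge1$. Write $N=N_{j-1}$, $l=l_j$ and $Q=Q^{j-1}=\mathcal P_N/J$. Put $\gamma=\theta^{j-1}(Q)$ and $\beta=\theta^{j-1}_N/\gamma\le\frac12\rho^{-N}$. Define
\begin{equation}\label{eq:new}
\theta^j(L)=\gamma\dim L_\rt+\sum_{s=0}^{l-1}\beta^sq^{-sN}\sum_{|r|=sN}\Bigl(\theta^{j-1}(L[r,N])-\gamma\dim L_r\Bigr).
\end{equation}
This is a weight of length $N_j$, and its last coefficient is $\gamma\beta^l$.

Let $\widetilde Q$ be the largest quotient of $\mathcal P_{N_j}$ such that $\widetilde Q_rJ=0$ for all $r$ with $|r|\in\{0,N,\dots,(l-1)N\}$. By \eqref{eq:gate}, $\widetilde Q[r,N]\cong\widetilde Q_r\otimes Q$ for these $r$. Therefore $\theta^j(\widetilde Q)=\gamma$. Factoring out the images of the spaces $W_{j,v}$ changes only the last level, and lowers $\theta^j$ by at most
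$$\gamma\beta^lC_j\rho^{N_j}\le\gamma2^{-l}C_j\le\gamma/2 .$$
Apply (S1) to the result to get $Q^j$. Then $\theta^j(Q^j)\ge\gamma/2$, whereas $2\rho^{N_j}\gamma\beta^l\le2^{1-l}\gamma\le\gamma/2$. This proves \eqref{eq:ind}.

Call a block of length $N_j$ \emph{$j$-good} if it is $\theta^j$-semistable and is a quotient of a direct sum of copies of $Q^j$. We claim that if $L$ is $j$-good and $|r|=sN$ with $s<l$, then $L[r,N]$ is $(j-1)$-good.

By \eqref{eq:gate}, $L[r,N]$ is generated by $L_r$. As $L_rJ=0$, it is a quotient of a sum of copies of $Q$. Now let $K$ be a submodule of $L[r,N]$, and let $K'$ be the submodule of $L$ which it generates. Consider \eqref{eq:new} for $K'$. If $r'$ is a vertex in the sum with $|r'|>|r|$, then $K'[r',N]$ is generated by $K'_{r'}$, so it is a quotient of $Q^{\oplus\dim K'_{r'}}$. By (S2) the term of $r'$ is at most $0$. The term of $r$ is
$$\beta^sq^{-sN}\bigl(\theta^{j-1}(K)-\gamma\dim K'_r\bigr).$$
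The remaining terms add up to $\beta^sq^{-sN}\gamma\dim K'_r$. For $s=0$ this is the first term of \eqref{eq:new}, and for $s>0$ it is the term of the prefix of $r$ of length $(s-1)N$. Thus $0\le\theta^j(K')\le\beta^sq^{-sN}\theta^{j-1}(K)$, which proves the claim.

For each $v$, the kernels of the maps $\Gamma(\rt,v)\to Q^j_v$ increase with $j$, and so they stabilize. Let $M$ be the limit module. It has $M_\rt=\kk$, because all $Q^j$ are nonzero. If $N_i$ divides $|r|$, then $M[r,N_i]=Q^j[r,N_i]$ for large $j$, and this block is $i$-good by repeated use of the claim. For $i=0$ this gives (1), and for $i\ge1$ it gives (2).
\end{proof}

Let $F$ be the free group on a finite set $\Sigma$. A quiver of period $B$ is \emph{labelled} if each arrow carries a label from $\Sigma$, compatibly with the identifications, and each vertex carries a scalar $\zeta(v)\in\kk^*$, with $\zeta(rv)=\zeta(v)$ for gates $r$ and $v\ne\rt$. The assignment
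$$x\longmapsto\sum_v\zeta(v)e_v+\sum(\text{arrows labelled }x),\qquad x\in\Sigma,$$
defines a homomorphism from $F$ to the units of the algebra of formal sums of paths. Let $g^{v,w}\in\Gamma(v,w)$ be the components of the image of $g\in F$. For $v\le w$ let $\Lambda[v,w]$ be the finite-dimensional algebra spanned by the paths whose endpoints lie between $v$ and $w$ (inclusive). Keeping only these paths gives a homomorphism $F\to\Lambda[v,w]^*$.

For any module $M$, the group $F$ acts on $\prod_vM_v$. We say that $g$ has \emph{width less than $N$} on $M$ if $M_vg^{v,w}=0$ whenever $|w|-|v|\ge N$. If $x^{-1}$ has finite width for each $x\in\Sigma$, then $F$ preserves $\bigoplus_vM_v$, and we denote this representation by $M$ too. The image of $F$ is residually finite: it acts on the finite-dimensional truncations of $M$, and finitely generated subgroups of $GL_m(\kk)$ are finite.

\begin{Lemma}\label{cut}
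Let $r$ be a gate, let $v\le r\le w$, and let $g$ be a word in $\Sigma^{\pm1}$. Then
$$g^{v,w}\in\sum_{u\text{ a suffix of }g}\Gamma(v,r)\,u^{r,w}\qquad\text{and}\qquad g^{v,w}\in\sum_{u\text{ a prefix of }g}u^{v,r}\,\Gamma(r,w).$$
\end{Lemma}

\begin{proof}
Work in $\Lambda[v,w]$ and put $e=\sum_{r\le w'\le w}e_{w'}$. For $x\in\Sigma$ we have $exe=ex$, and $(1-e)xe$ is a sum of arrows ending at $r$. Hence $e_vgxe-e_vgex\in\Gamma(v,r)$. Applying this to $gx^{-1}$ gives $e_vgx^{-1}e-e_vgex^{-1}\in\Gamma(v,r)x^{-1}$. By induction on the length of $g$, the element $e_vge$ lies in the sum of the spaces $\Gamma(v,r)u$ over the suffixes $u$. This is the first assertion. The second follows by reversing all arrows and words.
\end{proof}

\begin{Definition}
Let $\mathcal Q$ be a class of labelled quivers of period $B$, possibly with different values of $q$. A set $\E\sub F$ is \emph{thin} for $\mathcal Q$ if there are a finite set $E\sub F$ and a constant $C$ such that
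\begin{enumerate}
\item each element of $\E$ is represented by a word all of whose subwords represent elements of $E\E E$;
\item for each quiver in $\mathcal Q$ and all $v\le w$, the image of $\E$ in $\Lambda[v,w]$ spans a space of dimension at most $C\rho^m$, where $m=|w|-|v|+1$.
\end{enumerate}
\end{Definition}

\begin{Corollary}\label{tool}
Suppose that the numbers $\dim\Gamma(\rt,v)$, $|v|=B$, are bounded over $\mathcal Q$, and let $\E_1,\E_2,\dots$ be thin for $\mathcal Q$. There are integers $N_1,N_2,\dots$ with the following property. For every quiver in $\mathcal Q$ and every admissible weight $\theta$, there is a nonzero module $M$ such that all blocks $M[r,B]$ are $\theta$-semistable and all elements of $\E_j$ have width less than $2N_j$ on $M$.
\end{Corollary}

\begin{proof}
Let $\kappa$ be the bound on $\dim\Gamma(\rt,v)$, and let $E,C$ witness the thinness of $\E_j$. Put $C_j=\kappa|E|^2C$ and choose the $N_j$ as in Proposition \ref{prune}. They do not depend on the quiver. For $|v|=N_j$ let $v_1$ be the prefix of $v$ of length $B$, and put
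$$W_{j,v}=\Gamma(\rt,v_1)\cdot\operatorname{span}\{u^{v_1,v}:u\in E\E_jE\}.$$
This space has dimension at most $C_j\rho^{N_j}$. Let $M$ be given by Proposition \ref{prune}.

Let $g\in\E_j$, and let $w\le w'$ satisfy $|w'|-|w|\ge2N_j$. There are $r$ and $v$ with $w\le r<rv\le w'$, where $N_j$ divides $|r|$ and $|v|=N_j$. Apply Lemma \ref{cut} at the gates $rv_1$ and $rv$, and \eqref{eq:gate} at $r$. We get $g^{w,w'}\in\Gamma(w,r)W_{j,v}\Gamma(rv,w')$. Hence $M_wg^{w,w'}=0$.
\end{proof}

\begin{Lemma}\label{finite}
Let $P\le F$ be finitely generated, and consider a family of modules over labelled quivers. Suppose that for some $N$, every $g\in P$ has width less than $N$ on all these modules, and $g^{v,v}=e_v$ for all $v$. Then $P$ acts on their product through a finite $p$-group.
\end{Lemma}

\begin{proof}
A product of $N$ factors $g-1$ with $g\in P$ raises the level by at least $N$. It is also a linear combination of elements of $P$, so it acts as zero. Thus the operators $g-1$, for $g$ in a finite symmetric generating set of $P$, generate a finite nilpotent $\mathbb F_p$-algebra $\mathcal N$. The image of $P$ lies in $1+\mathcal N$.
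\end{proof}

\section{Construction of groups with a given Tarski number}\label{sec:main}

We now prove Theorem \ref{thm:1}. The free group of rank $2$ settles the case $k=4$. So let $k=n+3$ with $n\ge2$, and let $F$ be free on a set $\Sigma$ of size $n+1$.

Let $\Omega$ be the grid graph on $\{0,\dots,n\}^n$. Given $\mathbf s=(s_1,\dots,s_n)\in F^n$, label each edge of $\Omega$ in the positive $i$-th direction by $s_i$ and its reverse by $s_i^{-1}$. Let $\E(\mathbf s)\sub F$ be the set of products of labels along paths in $\Omega$.

Put $D=(2n+1)^n$. Since $(n-1)\sum_{e=1}^Dn^{-e}<1$, we can fix $\rho$ with $1<\rho<n$ and
$$\eta:=1-(n-1)\sum_{e=1}^D\rho^{-e}>0 .$$
Then fix $B\ge2$ with $n^{B-1}\ge2\rho^B$. This is where the strict inequality $\rho<n$ is needed.

\begin{Lemma}\label{thin}
Every set $\E(\mathbf s)$ is thin for the class of all labelled quivers of period $B$.
\end{Lemma}

\begin{proof}
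Spell each $s_i$ as a word in $\Sigma^{\pm1}$. The first condition holds with $E$ the set of subwords of the words $s_i^{\pm1}$.

For the second, let $\Lambda=\Lambda[v,w]$, and let $e_1,\dots,e_m$ be its trivial paths in increasing order. Call their linear combinations \emph{diagonal}. Write the image of $s_i$ as $d_i+\nu_i$, where $d_i$ is diagonal and $\nu_i$ is a combination of nontrivial paths. The spaces $\I_a=\Lambda(e_a+\dots+e_m)$, with $\I_a=0$ for $a>m$, satisfy $\I_a\nu_i\sub\I_{a+1}$.

We may assume that $d_1$ has distinct entries $\mu_1,\dots,\mu_m$. Indeed, extend scalars to $\kk(\varepsilon)$ and add to $s_1$ the product of $\varepsilon$ with a diagonal element having distinct entries. All the products under consideration are regular at $\varepsilon=0$, so the dimension of their span does not decrease.

We may further assume that $\nu_1=0$. Indeed, $\I_a(s_1-\mu_a)\sub\I_{a+1}$, so $\prod_a(s_1-\mu_a)=0$. Let $p_a$ be the Lagrange interpolation polynomials for the $\mu_a$, and let $u=\sum_ap_a(s_1)e_a$. Then $u$ has diagonal part $1$ and $s_1u=ud_1$. We conjugate all the $s_i$ by $u$.

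Let $\mathcal L$ be the span of the elements $d_1^{k_1}\cdots d_n^{k_n}$ with $|k_i|\le n$, so $\dim\mathcal L\le D$. Expand the label of a path in $\Omega$ using
$$s_i=d_i+\nu_i,\qquad s_i^{-1}=d_i^{-1}-d_i^{-1}\nu_id_i^{-1}+d_i^{-1}\nu_id_i^{-1}\nu_id_i^{-1}-\cdots .$$
In each resulting term, the exponents of any maximal run of diagonal factors form the displacement vector of a subpath. So the label lies in the span $\mathcal H$ of all products
$$\lambda_0\nu_{i_1}\lambda_1\cdots\nu_{i_t}\lambda_t,\qquad t\ge0,\quad\lambda_j\in\mathcal L,\quad 2\le i_j\le n .$$

By Gaussian elimination, for each $a$ the space $\mathcal L$ is spanned by elements $\lambda_{a,0},\dots,\lambda_{a,D-1}$ such that $\lambda_{a,e}$ has zero entries in positions $a,\dots,a+e-1$. For $y\in\I_a$ we then have
$$y\mathcal H=y\mathcal L+\sum_{i=2}^n\sum_{e=0}^{D-1}(y\lambda_{a,e}\nu_i)\mathcal H,\qquad y\lambda_{a,e}\nu_i\in\I_{a+e+1}.$$
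For $t\le m$ let $h(t)$ be the maximum of $\dim y\mathcal H$ over $y\in\I_{m+1-t}$. Then $h(t)=0$ for $t\le0$, and $h(t)\le D+(n-1)\sum_{e=1}^Dh(t-e)$. By induction $h(t)\le(D/\eta)\rho^t$. In particular $\dim\mathcal H\le(D/\eta)\rho^m$.
\end{proof}

Next we specify the quivers. Take $q\ge2$ and a partition $\Sigma=\Sigma_1\sqcup\Sigma_2$ with $1\le|\Sigma_1|\le|\Sigma_2|$, and pick $x_0\in\Sigma_1$. Whenever $v<w$ and no gate lies strictly between them, draw one arrow from $v$ to $w$ for each label in $\Sigma\setminus\{x_0\}$. If $|\Sigma_1|\ge2$ and $v$ is a gate, draw also one with label $x_0$. Let $d\in\{n,n+1\}$ be the number of arrows from a gate to such a vertex $w$. For $v\ne\rt$ let $\zeta(v)$ be an injective function of the pair formed by $|v|\bmod B$ and the last letter of $v$. Put $\zeta(\rt)=1$.

Put $\omega_b=n^{-b}$ for $1\le b<B$ and $\omega_B=\omega_{B-1}/(n-1)$. Define
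$$\chi_b(L)=\dim_bL-n\sum_{0<a<b}\dim_aL-d\dim_0L,\qquad\theta(L)=\frac{\dim_0L}{n-1}+\sum_{b=1}^B\omega_b\chi_b(L).$$
All $\chi_b$ vanish on $\mathcal P_B$. Thus $\theta(\mathcal P_B)=1/(n-1)=n^{B-1}\theta_B$, and $\theta$ is admissible. Also $\dim\Gamma(\rt,v)\le(n+1)^B$ for $|v|=B$.

Apply Corollary \ref{tool} to the class of these quivers and to an enumeration of the sets $\E(\mathbf s)$, $\mathbf s\in F^n$. We obtain a module for every $q$ and every partition. Each element of $F$ belongs to some $\E(\mathbf s)$ and therefore has finite width. Let $G$ be the image of $F$ acting on the direct sum of all these modules. It is residually finite and is generated by $k-2$ elements.

\begin{Lemma}\label{lower}
$\T(G)\ge n+3$.
\end{Lemma}

\begin{proof}
Otherwise there is a Hall pair whose union lies in a set $S=\{1,s_1,\dots,s_n\}$. Then $|AS|\ge2|A|$ for all finite $A\sub G$. Lift the $s_i$ to $F$, and let $P\le F$ consist of the labels of the closed paths in $\Omega$ based at the origin. It is finitely generated, since $\Omega$ is finite. The label of a closed path has exponent sum zero in every $s_i$, so $g^{v,v}=e_v$ for $g\in P$. The widths of the elements of $P$ are bounded uniformly over our modules. By Lemma \ref{finite}, $P$ has finite image in $G$.

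For a vertex $\mathbf u$ of $\Omega$ let $P_{\mathbf u}\sub G$ be the set of labels of paths from the origin to $\mathbf u$. This is a coset of the image of $P$. Consider the functions
$$\mu=\sum_{\mathbf u}1_{P_{\mathbf u}},\qquad\mu'=\mu+\sum_{i=1}^n\ \sum_{\mathbf u:\,u_i=n}1_{P_{\mathbf u}s_i}$$
on $G$. If $u_i<n$, then $P_{\mathbf u}s_i=P_{\mathbf u'}$ for the next vertex $\mathbf u'$ in direction $i$. Therefore $\mu'(gs)\ge\mu(g)$ for all $g\in G$ and $s\in S$, that is, $\{\mu\ge t\}S\sub\{\mu'\ge t\}$ for all $t$. Summing over $t=1,2,\dots$ gives $\sum\mu'\ge2\sum\mu$. But $\sum\mu'=(1+\frac n{n+1})\sum\mu$.
\end{proof}

\begin{Proposition}\label{upper}
Let $M$ be the module associated with $q$ and $\Sigma=\Sigma_1\sqcup\Sigma_2$, and let $S_i=\{1\}\cup\Sigma_i$. Then $M$ is $c$-expanding for $(S_1,S_2)$, where $c=1-1/q$.
\end{Proposition}

\begin{proof}
Suppose not. Let $(U_1,U_2)$ be a minimal pair and $Z=U_1S_1+U_2S_2$. Since $Z$ contains $U_1$ and $U_2$, both are nonzero. We shall find a submodule of negative weight in a block of $M$.

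Let $I=\{i:|\Sigma_i|\ge2\}$, and note that $2\in I$. Among the vertices at which $\sum_{i\in I}U_i$ has a nonzero component, choose one of greatest level. Write it as $rv_0$, with $r$ a gate and $|v_0|<B$. From now on we work in $M[r,B]$ and write $v$ for $rv$.

Let $\pi_v$ be the projection of $M$ onto $M_v$, and let
$$\psi_v=\sum_{\rt<v'\le v}\pi_{v'},\qquad\phi^i_v=\begin{cases}\pi_\rt+\psi_v&\text{if }i\in I,\\ \psi_v&\text{if }i\notin I.\end{cases}$$
No arrow jumps over $r$, and if $1\notin I$ then no arrow has its label in $\Sigma_1$. Hence for $x\in S_i$ the vector $\psi_v(ux)$ depends only on $\phi_v^i(u)$. Put
$$a_i(v)=\dim\phi^i_v(U_i),\qquad z(v)=\dim\psi_v(Z),$$
and let $\bar a_i(b)$ and $\bar z(b)$ be their averages over the vertices of level $b$.

\smallskip
\emph{Step 1. For $1\le b\le B$ and $\epsilon_b=(\bar a_1(b-1)+\bar a_2(b-1))/q$, we have}
\begin{equation}\label{eq:step1}
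\bar z(b)\le\bar a_1(b-1)+\bar a_2(b)-\epsilon_b,\qquad\bar z(b)\le\bar a_1(b)+\bar a_2(b-1)-\epsilon_b .
\end{equation}

Fix $v$ of level $b-1$, and let $w$ range over its $q$ children. Let $\pi$ be the projection onto $Y=\bigoplus_wM_w$. Let $\Delta$ be the operator on $Y$ which acts on $M_w$ as $\zeta(w)$. If $\phi^i_v(u)=0$ and $x\in\Sigma_i$, then $\psi_v(ux)=0$ and $\pi(ux)=\pi(u)\Delta$. So the spaces
$$U_i'=\pi(U_i\cap\ker\phi^i_v),\qquad Z'=\pi(Z\cap\ker\psi_v)$$
satisfy $U'_i+U_i'\Delta\sub Z'$.

Let $Y''=\bigoplus_wY''_w$, where $Y''_w=M_w/\pi_w(U_2')$. The operator $\Delta$ acts on $Y''$. Let $\pi''\colon M\to Y''$ be the natural map, and let $U''_1$ and $Z''$ be the images of $U_1'$ and $Z'$ in $Y''$. The image of $U_2'$ is zero. Lemma \ref{minimal}, applied to the maps $(\phi^1_v,\pi'')$, $(\phi^2_v,\pi'')$ and $(\psi_v,\pi'')$, gives
\begin{equation}\label{eq:a}
z(v)+\dim Z''\le c\,\bigl(a_1(v)+\dim U_1''+a_2(v)\bigr).
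\end{equation}

The projection of $Z''$ to $Y''_w$ has dimension
$$\dim\pi_w(Z')-\dim\pi_w(U_2')=\bigl(z(w)-z(v)\bigr)-\bigl(a_2(w)-a_2(v)\bigr).$$
Its kernel contains $U_1''(\Delta-\zeta(w))$. Since the scalars $\zeta(w)$ are distinct, this subspace has dimension $\dim U_1''-\dim(U_1''\cap Y_w'')$. Moreover $\sum_w\dim(U_1''\cap Y''_w)\le\dim U_1''$. Averaging over $w$, we get
$$\frac1q\sum_w\bigl(z(w)-a_2(w)\bigr)-z(v)+a_2(v)\le\dim Z''-c\dim U_1'' .$$
Adding \eqref{eq:a} and averaging over $v$ gives the first inequality in \eqref{eq:step1}. The same argument with the indices $1$ and $2$ exchanged gives the second.

\smallskip
\emph{Step 2. Let $L$ be the submodule of $M[r,B]$ generated by the spaces $\pi_v(U_1+U_2)$ for $1\le|v|\le B$ and $\pi_\rt(U_i)$ for $i\in I$. Then for $1\le b\le B$,}
\begin{equation}\label{eq:step2}
\chi_b(L)\le\bar z(b)-|\Sigma_1|\,\bar a_1(b-1)-|\Sigma_2|\,\bar a_2(b-1).
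\end{equation}

Let $w$ have level $b$ and parent $v$. Put $L^{v}=\bigoplus_{\rt<v'\le v}L_{v'}$ and $L^w=L^v\oplus L_w$. Note that $\psi_w(Z)\sub L^w$. Let $\Sigma'$ be the set of the $d$ labels of arrows leaving a gate. Define
$$\Phi\colon(L^v\otimes\kk\Sigma)\oplus(L_\rt\otimes\kk\Sigma')\to L^w,\qquad\Phi(u\otimes x)=\psi_w\bigl(ux-\zeta(w)u\bigr).$$

If $\rt<v'\le v$, then $x_0$ acts on $L_{v'}$ as the scalar $\zeta(v')\ne\zeta(w)$. So the image of $\Phi$ contains $L^v$. It therefore also contains the images of all the arrows of $L$ that end at $w$. These images span $L_w$ together with $\pi_w(U_1+U_2)$. Hence
$$L^w=\operatorname{im}\Phi+\psi_w(Z).$$

For $u\in U_i$ and $x\in\Sigma_i$ we have $\Phi(\phi^i_v(u)\otimes x)=\psi_w(ux-\zeta(w)u)$, because the component of $u$ at $w$ does not contribute to the right side. This vector lies in $\psi_w(Z)$. Thus $\Phi$ maps the subspace $\bigoplus_i\phi^i_v(U_i)\otimes\kk\Sigma_i$ of its domain into $\psi_w(Z)$. It follows that
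$$\dim L^w\le z(w)+(n+1)\dim L^v+d\dim L_\rt-|\Sigma_1|\,a_1(v)-|\Sigma_2|\,a_2(v).$$
Averaging over $w$ gives \eqref{eq:step2}.

\smallskip
\emph{Step 3. We have $\theta(L)<0$.}

Put $\alpha_i=(|\Sigma_i|-1)/(n-1)$. Then $\alpha_1+\alpha_2=1$ and $|\Sigma_i|-\alpha_{3-i}=n\alpha_i$. Let $f(b)=\alpha_1\bar a_1(b)+\alpha_2\bar a_2(b)$. Multiply the two inequalities \eqref{eq:step1} by $\alpha_2$ and $\alpha_1$ respectively, add them, and substitute in \eqref{eq:step2}. The result is
$$\chi_b(L)\le f(b)-nf(b-1)-\epsilon_b .$$
By the choice of $r$ we have $f(B)=f(B-1)>0$, and in particular $\epsilon_B>0$. The choice of the $\omega_b$ makes the following sum telescope:
$$\sum_{b=1}^B\omega_b\bigl(f(b)-nf(b-1)\bigr)=-f(0).$$
Finally, $\dim L_\rt\le\sum_{i\in I}a_i(\rt)\le(n-1)f(0)$. Thus $\theta(L)\le-\omega_B\epsilon_B<0$, contrary to the semistability of $M[r,B]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
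Fix a partition of $\Sigma$ as above. By Proposition \ref{upper} and Lemma \ref{transfer}, all finite $A_1,A_2\sub G$ satisfy
$$|A_1S_1\cup A_2S_2|\ge(1-1/q)(|A_1|+|A_2|)$$
for every $q\ge2$. Hence the images of $S_1$ and $S_2$ in $G$ form a Hall pair. Since $|S_1|+|S_2|=n+3$, Lemma \ref{lower} shows that $\T(G)=n+3=k$ and that these images have sizes $|\Sigma_1|+1$ and $|\Sigma_2|+1$. Varying the partition gives all the required sizes.
\end{proof}

\begin{Corollary}\label{cor:free}
For every $k\ge4$, the free group of rank $k-2$ has a faithful transitive action with Tarski number $k$.
\end{Corollary}

\begin{proof}
For $k=4$ take the regular action. For $k\ge5$ let $G=F/R$ be as above. Enumerate the pairs of finite subsets of $F$ which are not Hall pairs for $F\acts G$. The failure of the $j$-th pair is caused by finitely many relations. So this pair also fails for the action on the cosets of some finitely generated subgroup $R_j\le R$, and $R_j$ has infinite index in $F$.

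Attaching the Stallings cores of the $R_j$ along a ray gives a subgroup $H\le F$ which is generated by one conjugate of each $R_j$ and contains no nontrivial normal subgroup of $F$. This is the construction in the proof of \cite[Theorem 5.1]{G}; it is written there for rank $3$ and applies unchanged to larger ranks. Since $H\le R$, there are equivariant surjections $R_j\backslash F\to H\backslash F\to G$. By Theorem \ref{hall}, the faithful action $F\acts H\backslash F$ has the same Hall pairs as $F\acts G$.
\end{proof}

\section{Unbounded Tarski numbers}\label{sec:unbounded}

We first prove Theorem \ref{thm:2}. Write $k=2h+2$ with $h\ge2$. Let $F$ be free on $\Sigma=\Sigma_1\sqcup\Sigma_2$, where $|\Sigma_1|=|\Sigma_2|=h$. Put $\rho=h-\frac12$ and $\sigma=h-\frac34$, and choose $B\ge2$ with $(1-1/h)h^B\ge2\rho^B$.

We use a single quiver, with $q=1$, and identify each vertex with its level. For each $x\in\Sigma$ there is one arrow $\nu_x$ from $t$ to $t+1$, labelled $x$, and $\zeta(t)=1$ for all $t$. Thus $x$ acts as $1+\nu_x$. The weight
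$$\theta(L)=\Bigl(1-\frac1h\Bigr)\dim L_0+\sum_{b=1}^Bh^{-b}\bigl(\dim L_b-2h\dim L_{b-1}\bigr)$$
is admissible.

For $\delta\ge1$ let $F_\delta$ be the kernel of the map $x\mapsto1+\nu_x$ from $F$ to the units of the finite ring $\mathbb F_p\la\nu_x:x\in\Sigma\ra/(\text{monomials of degree}\ge\delta)$. It has finite index in $F$, and $F_1=F$.

Every subgroup $P\le F_\delta$ generated by at most $\sigma^\delta$ elements $s_i$ is thin. The first condition holds as in Lemma \ref{thin}. For the second, in an algebra $\Lambda[v,w]$ with $m$ vertices the span of $P$ is spanned by products of at most $m/\delta$ factors $s_i-1$. There are at most $(m+1)\sigma^m$ such products, and $\sigma<\rho$.

Apply Corollary \ref{tool} to all these subgroups, for all $\delta$. Let $M$ be the resulting module, let $G$ be the image of $F$ acting on $M$, and let $G_\delta$ be the image of $F_\delta$. By Lemma \ref{finite}, any $\lfloor\sigma^\delta\rfloor$ elements of $G_\delta$ generate a finite $p$-group. In particular $G$ is a residually finite $p$-group.

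If $(S_1,S_2)$ is a Hall pair for a group, then $\la S_1\ra$ is infinite, as observed in \cite{EGS}: otherwise $A_1=S_2\la S_1\ra$ and $A_2=\{1\}$ would violate the condition. The same holds for $\la S_2\ra$. Since we may take $1\in S_1\cap S_2$, we obtain
\begin{equation}\label{eq:low}
\T(G_\delta)\ge2\lfloor\sigma^\delta\rfloor+4,\qquad\text{and in particular}\quad\T(G)\ge2h+2 .
\end{equation}

\begin{Lemma}\label{upper2}
The representation $M$ is $1$-expanding for $(S_1,S_2)$, where $S_i=\{1\}\cup\Sigma_i$.
\end{Lemma}

\begin{proof}
Otherwise let $(U_1,U_2)$ be a minimal pair and $Z=U_1S_1+U_2S_2$. Let $r$ be the last gate such that $U_1+U_2$ has a nonzero component at some level $\ge r$. Renumber the levels so that $r$ becomes $0$. Let $\pi_b$ be the projection onto $M_b$, and put $\phi_b=\pi_0+\dots+\pi_b$ and $\psi_b=\pi_1+\dots+\pi_b$, with $\phi_{-1}=\psi_0=0$. Consider the spaces of leading terms
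$$U_{i,b}=\pi_b(U_i\cap\ker\phi_{b-1})\quad(0\le b\le B),\qquad Z_b=\pi_b(Z\cap\ker\psi_{b-1})\quad(1\le b\le B).$$
Put $u_b=\dim U_{1,b}+\dim U_{2,b}$ and $z_b=\dim Z_b$. Then $u_B=0$, and some $u_b$ is positive. By Lemma \ref{minimal}, $z_1+\dots+z_b\le u_0+\dots+u_b$, with strict inequality for $b=B$. Summation by parts gives
\begin{equation}\label{eq:parts}
\sum_{b=1}^Bh^{-b}z_b<\frac{u_0}h+\sum_{b=1}^{B-1}h^{-b}u_b .
\end{equation}

Let $L\sub M[r,B]$ be generated by all the $U_{i,b}$. For $b\ge1$ the space $Z_b$ contains $U_{i,b}$, and it contains $U_{i,b-1}\nu_x$ for $x\in\Sigma_i$. So the map $L_{b-1}\otimes\kk\Sigma\to L_b$ given by the arrows is onto modulo $L_b\cap Z_b$, and it sends a subspace of dimension $hu_{b-1}$ into $Z_b$. Hence
$$\dim L_b-2h\dim L_{b-1}\le z_b-hu_{b-1}.$$
Together with $\dim L_0\le u_0$ and \eqref{eq:parts}, this yields $\theta(L)<0$, a contradiction.
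\end{proof}

By Lemmas \ref{upper2} and \ref{transfer}, $\T(G)\le2h+2$. In view of \eqref{eq:low} and $\sigma>1$, Theorem \ref{thm:2} follows. \hfill$\qed$

\begin{proof}[Proof of Theorem \ref{thm:3}]
Both sets in a Hall pair have at least two elements, so the action has a Hall pair $(\{1,a\},\{1,b,c\})$, possibly with $b=c$. Restricting to a subgroup cannot decrease the Tarski number, so we may assume that $H$ is normal. Choose $e\ge1$ with $a^e\in H$. The set
$$T=\{a^{ie}sa^{-ie}s^{-1}:0\le i\le4,\ s\in\{b,c\}\}$$
lies in $H$ and has at most $9$ elements. It suffices to show that $|AT|\ge2|A|$ for every finite $A\sub X$, since then $(T,T)$ is a Hall pair.

Let the free group on three letters $a,b,c$ act on $X\times\mathbb Z$ by
$$(u,t)a=(ua,t+1),\qquad(u,t)b=(ub,t),\qquad(u,t)c=(uc,t).$$
By Theorem \ref{hall}, $(\{1,a\},\{1,b,c\})$ is a Hall pair for this action. Put
$$A_2=\bigcup_{i=0}^4Aa^{ie}\times\{ie\},$$
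so that $|A_2|=5|A|$. Let $m$ be the number of $\la a\ra$-orbits meeting $A_2\{1,b,c\}$. Choose a finite segment in each of these orbits so that the union $A_1$ of the segments contains $A_2\{1,b,c\}$. Then
$$|A_1\{1,a\}\cup A_2\{1,b,c\}|=|A_1|+m,$$
and hence $m\ge5|A|$.

On the other hand, the orbit of $(ua^{ie}s,ie)$ contains $(ua^{ie}sa^{-ie},0)$. So each of the $m$ orbits meets $(A\cup ATb\cup ATc)\times\{0\}$. Therefore $5|A|\le|A|+2|AT|$, as required.
\end{proof}

\end{document}
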